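# The Total Coloring Conjecture for all graphs of large maximum degree

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Graphs are finite and simple. The total chromatic number $\chi''(G)$ is the least number of colors needed to color $V(G)\cup E(G)$ so that adjacent or incident elements get different colors. The Total Coloring Conjecture of Behzad and Vizing states that $\chi''(G)\le\Delta+2$, where $\Delta$ is the maximum degree. Write $n=|V(G)|$. The best previous results for large $\Delta$ are the following.

* Molloy and Reed [11] proved $\chi''\le\Delta+10^{26}$ for large $\Delta$.
* Dalal, McDonald and Shan [3] proved $\chi''\le\Delta+2\lceil n/(\Delta+1)\rceil$.
* Hilton and Hind [8] proved the conjecture for $\Delta\ge3n/4$. For fixed $c>0$ and large $n$, it was proved for regular graphs of degree at least $(1/2+c)n$ in [3], and for minimum degree at least $(1/2+c)n$ in [7]. Most recently, Chen, Folz and Shan [2] proved it for large $n$ and $\Delta\ge(n-1)/2$.

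We remove all assumptions on $n$.

**Theorem 1.** *There is an absolute constant $\Delta_0$ such that every graph of maximum degree $\Delta\ge\Delta_0$ satisfies $\chi''(G)\le\Delta+2$.*

The bound is attained by $K_{\Delta,\Delta}$. We do not compute $\Delta_0$, and we prove nothing for smaller degrees.

**Outline.** A *hole* is a vertex together with a color missing from its edges. In a $(\Delta+2)$-edge-coloring of a $\Delta$-regular graph, each vertex has two holes. One must carry the vertex color, and the other is spare.

We remove color classes in batches by rounding fractional matchings (Sections 3 and 4). Coloring a vertex consumes, on average, one spare hole nearby. Away from near-copies of $K_{\Delta+1}$ and $K_{\Delta,\Delta}$, this cost can be reduced slightly (Section 7). The saved holes let us color the remaining edges without the extra color in Vizing's theorem (Section 5). The near-copies are temporarily replaced by gadgets (Section 6) and colored last (Section 8).

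Several ideas come from earlier work. The separate treatment of dense sets, of outside vertices with many neighbors in them, and of sparse neighborhoods follows Molloy and Reed [11]. Rounding by merging matchings is due to Arora, Frieze and Kaplan [1]. Finishing on a bipartite graph is as in [3, 12]. Completion from prescribed palettes is also used in [2].

## 2. Conventions and tools

Every graph of maximum degree $\Delta$ lies in a $\Delta$-regular graph, so assume that $G$ is $\Delta$-regular. Asymptotics refer to $\Delta\to\infty$, uniformly in $n$. Put
$$\lambda=\ln\Delta,\quad \mu=\lambda^{-10},\quad \varepsilon=\mu^{10},\quad \delta=\varepsilon^{10},\quad \gamma=\delta/\lambda^2,\quad \eta=\gamma^{C_1}.$$
Here $C_1\ge100$ is an absolute constant fixed in Section 7. Constants in $O(\cdot)$ do not depend on it. Let $s$ be the least power of two with $s\ge\eta^{-100}$. The notation $\tilde O$ hides any fixed power of $\lambda$, so $s=\tilde O(1)$. The integer $k$ always satisfies $\Delta^{1/100}\le k\le\Delta+2$.

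For a function $f$ on vertices, write $f(S)=\sum_{v\in S}f(v)$. For an edge weighting $x$, let $\partial x(v)$ be the total weight at $v$, and call $1-\partial x(v)$ the *deficiency* of $v$. A nonempty set is *$t$-closed* if each of its vertices has at most $t$ neighbors outside it. We write $\operatorname{cod}(u,v)$ for the number of common neighbors of distinct $u,v$.

We use the theorems of Hall, König and Vizing, integrality of flows, and the following results.

* **Edmonds [4].** A nonnegative weighting with nonnegative deficiencies lies in the matching polytope if, for every odd set $S$ with $|S|\ge3$, the deficiency of $S$ plus the weight leaving $S$ is at least 1. For bipartite graphs the odd-set condition is unnecessary.
* **Lovász [10].** If all degrees are odd, the edges decompose into paths with each vertex the end of exactly one. By adding pendant edges, every graph decomposes into paths with each vertex the end of at most two.
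* **Haxell [6].** In a graph of maximum degree $d\ge 1$, disjoint vertex sets of size at least $2d$ have an independent transversal.
* **The lopsided local lemma [5].** Suppose bad events have a symmetric neighbor relation, and each event $E$ has probability at most $p_E$ conditional on avoiding any set of its non-neighbors. If the sum of these bounds over each event and its neighbors is at most $1/4$, all events can be avoided.

A *local choice* is a choice of independent random variables subject to conditions, each failing with probability at most $e^{-\lambda^{3/2}}$ and sharing variables with $\Delta^{O(1)}$ others. The local lemma satisfies all such conditions at once. Unless explained, the probability bounds follow from the Chernoff–Hoeffding or McDiarmid inequalities. In particular, we may require a function of $\tilde O(k)$ variables, each with effect at most $c$, to be within $ck^{0.51}$ of its mean.

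We also need a special case of a theorem of Keevash.

**Theorem 2** ([9, Theorem 3.2]). *There is $\alpha>0$ such that the following holds for large $\Delta$. Let $F$ be a graph on $X=Y$, or a bipartite graph with sides $X,Y$, where $|X|,|Y|=(1\pm\alpha)\Delta$. Suppose each vertex is adjacent to all but $\alpha\Delta$ vertices of the opposite side. Give each $v$ a palette of $d_F(v)$ colors from $[\Delta+2]$, with each color absent from at most $\alpha\Delta$ palettes. Suppose each color lies in an even number of palettes in the first case, and in equally many palettes on both sides in the second. Then $F$ has a proper edge-coloring with these palettes.*

To obtain this form, add a vertex for each color and join it to the vertices whose palettes contain it. The required coloring is a decomposition into triangles, each containing one color vertex. The density hypotheses give Keevash's typicality condition, and the counting hypotheses are his divisibility conditions.

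## 3. Preliminary lemmas

**Relocation.** Suppose every vertex has a neighbor in $Z$. Given a real function $\varphi$ on the vertices, put $\omega(u)=\sum_{v\sim u}\varphi(v)/d(v)$. For each $u$, add $\varphi(u)/d(u)$ to every edge at $u$, and subtract $\omega(u)/d(u,Z)$ from every edge from $u$ to $Z$. The deficiency of $v$ changes by
$$-\varphi(v)+1_Z(v)\sum_{u\sim v}\frac{\omega(u)}{d(u,Z)}.\tag{1}$$
We call this *relocating $\varphi$ to $Z$*.

**Lemma 3.** *Let $F'\subseteq F$ have the same vertex set and degrees $(1\pm\tau)d'$ and $(1\pm\tau)d$. Let $N\ge\max(1,d/d')$, $\tau\ge1/d$ and $N^5\tau=o(1)$. Suppose*
$$\operatorname{cod}_{F'}/d'^2\le\operatorname{cod}_F/d^2+\tau/d.$$
*If $0<|S|\le Nd$ and at most $\tau d'|S|$ edges of $F'$ leave $S$, then some subset of $S$ is $O(N^2\sqrt\tau\,d)$-closed in $F$.*

*Proof.* Put $f(u)=d_F(u,S)/d$ and $f'(u)=d_{F'}(u,S)/d'$. Since $f'(S)\ge(1-2\tau)|S|$, we have $|S|\ge d'/2$ and $\sum f'^2\ge(1-4\tau)|S|$. Expanding both sums of squares in codegrees gives $\sum f^2\ge(1-O(N\tau))|S|$. Also $f\le1+\tau$ and $\sum f\le(1+\tau)|S|$. Hence
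$$\sum f(1+\tau-f)=O(N\tau)|S|.$$
All but $O(\tau)|S|$ vertices of $S$ have $f'\ge1/2$, and so $f\ge1/(2N)$. Thus at most $b=O(N^3\tau)d^2$ edges of $F$ leave $S$. Delete the at most $\sqrt b<|S|$ vertices having more than $\sqrt b$ neighbors outside $S$. The rest is $2\sqrt b$-closed. ∎

In the next lemma and in Section 4, all graphs lie in an ambient graph of maximum degree at most $\Delta$, in which distances are measured. A *local family* consists of vertex sets of size $\tilde O(k)$ and diameter at most 10, with each vertex in $\Delta^{O(1)}$ of them. We also prescribe $\Delta^{O(1)}$ subsets of each neighborhood, called *star sets*.

Let $x_1,\dots,x_s$ lie in the matching polytopes of edge-disjoint graphs $F_1,\dots,F_s$. Consider three kinds of statistics:

* *hole statistics:* for $T$ in the local family, the deficiency of $x_i$ on $T\cap V(F_i)$, for each $i$ separately and also summed over $i$;
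* *star statistics:* $\sum_i\sum_{v\in T}x_i(uv)$, for each star set $T$ at $u$;
* *pair statistics:* $\sum_{i\ne j}\sum_w x_i(uw)x_j(vw)$, for $u\ne v$.

Given matchings $M_i\subseteq F_i$, a *defect* is a pair $(i,v)$ such that $M_i$ misses $v$ although $x_i$ has deficiency zero there.

**Lemma 4.** *The $x_i$ can be replaced by matchings so that the square root of each hole statistic changes by at most $\lambda$. In addition, we may require either of the following:*

*(a) there are no defects;*

*(b) each ball of radius $s^{0.1}/4$ contains at most 8 defects, and each star or pair statistic changes by at most $s^{0.6}$.*

*Proof.* Approximate each $x_i$, to within $\Delta^{-100}$ on every edge, by the average of a list of $2^h$ matchings that cover all vertices of deficiency zero. No bound on $h$ is needed.

In round $j=h,\dots,1$, pair the $2^j$ members of each list and merge each pair as follows. Keep the common edges. On each component of the symmetric difference, keep the edges of one of the two matchings, chosen by an independent fair coin. A vertex covered by both matchings stays covered. Every statistic of the list averages is preserved in expectation; for pair statistics this uses $i\neq j$ in their definition.

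A hole statistic of current value $f$ depends only on the at most $2^jf$ paths ending at a counted hole. Each has effect $O(2^{-j})$. Thus, with failure probability $e^{-\lambda^{3/2}-j}$, the value $\sqrt f$ changes by $O(\sqrt{2^{-j}(\lambda^{3/2}+j)})$. These changes sum to $o(\lambda)$. Each event involves at most $2^j\Delta^2$ coins. Each coin is involved in $\Delta^{O(1)}$ events, through the two ends of its path. Applying the local lemma in each round proves (a).

For (b), put $R_j=3^{j/4}s^{0.1}$. Before tossing the coins of round $j$, divide each component into segments of $\lceil\Delta^{6R_j}\rceil$ edges and a shorter remainder. In each segment we *cut* one edge, deleting it from its matching.

We arrange that the cuts of rounds $j,j+4,j+8,\dots$ are pairwise at distance at least $R_j$. Those already made are $3R_j$ apart. A path with $\Delta^{2R_j}$ edges cannot stay within distance $R_j+1$ of one of them, so it has an edge at distance at least $R_j$ from all of them. Each segment therefore has at least $\Delta^{4R_j}/2$ such candidate edges. Each candidate is within distance $R_j$ of at most $s2^j\Delta^{2R_j}\le\Delta^{3R_j}$ others. Haxell's theorem supplies the cuts.

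Over the whole process, a ball of radius $s^{0.1}/4$ meets at most four cuts. Every defect is an end of a cut, and the cuts change each statistic by $O(1)$.

In round $j$, a star or pair statistic depends on at most $s2^j$ coins, each with effect $O(2^{-j})$. With failure probability $e^{-\lambda^2R_j}$, it changes by $O(\lambda\sqrt{s2^{-j}R_j})$. Since $3^{1/4}<2$, these changes sum to $O(\lambda s^{0.55})$. After cutting, each coin is involved in $\Delta^{O(R_j)}$ such events. The events sharing a coin with any given event thus have total probability at most
$$2^j\Delta^2\left(\Delta^{O(1)}e^{-\lambda^{3/2}-j}+\Delta^{O(R_j)}e^{-\lambda^2R_j}\right)\le\tfrac14 .$$
The local lemma applies again. ∎

**Lemma 5.** *Take a proper edge-coloring with $t\le\Delta$ colors, where $t$ is a power of two. Regard its holes as tokens attached to their vertices. Prescribe sets of at most $\Delta^3$ tokens, with each token in $\Delta^{O(1)}$ sets. We can recolor the graph, and match the tokens at each vertex to its missing colors, so that the following holds. In each prescribed set of $N$ tokens, the number $N_\beta$ of each color $\beta$ satisfies $|\sqrt{N_\beta}-\sqrt{N/t}|\le\lambda$.*

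*Proof.* Split the palette in half recursively. To split a group of $2^j$ colors, pair the colors of its two halves. For each pair, swap the two colors independently with probability $1/2$ on each component of the subgraph they form, including isolated vertices. Each coin affects at most two tokens. By a local choice, the square root of the average number of tokens per color changes by $O(\lambda^{3/4}2^{-j/2})$ on passing to either half. Sum over $j$. ∎

## 4. Removing a batch of matchings

For a graph $H$ with degrees in $[k-2,k]$, define $Pf(u)=f(N_H(u))/k$.

**Proposition 6.** *Let $P1_Z\ge\gamma$. Let $I_1,\dots,I_s$ be disjoint vertex sets, each meeting every $H$-neighborhood in at most $\lambda^4$ vertices. Let $x_i$ weight each edge of $H-I_i$ by $1/k+\tilde O(k^{-2})$, and let $y_i$ be its deficiency, extended by zero on $I_i$. Suppose that:*

* *$y_i$ is nonnegative and supported on $Z$, and $Py_i\ge1/(sk)$;*
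* *$y_i(S)\ge1+1/s$ for every $k^{0.9}$-closed set $S$ of $H$ disjoint from $I_i$.*

*Then there are edge-disjoint matchings $M_i\subseteq H-I_i$ with the following properties. Write $J_i=V(H)\setminus(I_i\cup V(M_i))$, $J=\bigcup J_i$ and $M=\bigcup M_i$.*

1. *The $J_i$ are disjoint subsets of $Z$.*
2. *For each star set $T\subseteq N_H(u)$, we have $|N_M(u)\cap T|=s|T|/k\pm s^{2/3}$. Also $\operatorname{cod}_M\le s^{2/3}$ and $|N_M(u)\cap J|\le s^{2/3}$.*
3. *For $T$ in the local family, $\sqrt{|J\cap T|}=\sqrt{\sum_i y_i(T)}\pm3\lambda$ and $\sqrt{|J_i\cap T|}=\sqrt{y_i(T)}\pm3\lambda$.*

*Proof.* Include all $H$-neighborhoods in the local family. Note that $y_i=\tilde O(1/k)$.

**Step 1: separating the holes.** Partition $Z$ randomly into $Z_0,\dots,Z_s$, each vertex joining each $Z_i$ with $i\ge1$ with probability $s^{-2}$. Put $\hat y_i=s^2y_i1_{Z_i}$. For each $u\notin I_i$, add $(y_i-\hat y_i)(u)/d_{H-I_i}(u)$ to every edge of $H-I_i$ at $u$. The new deficiency at a vertex differs from $\hat y_i$ by a sum of at most $k$ independent mean-zero terms of size $\tilde O(k^{-2})$.

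By a local choice, this difference is at most $k^{-1.45}$. We also require $\hat y_i(T)=y_i(T)\pm k^{-0.45}$ throughout the local family, and that each $|N_H(u)\cap Z_i|$ is within $k^{0.51}$ of its mean.

**Step 2: separating the edges.** We halve $H$ recursively into graphs $H_1,\dots,H_s$, passing half of the indices to each half. At depth $j$, a current graph $F$ has degrees $k/2^j+\tilde O(1)$. For each of its indices $i$, it carries a weighting $w_i=2^j/k+\tilde O(k^{-2})$ of $F-I_i$.

Put $I=\bigcup I_i$. Decompose $F-I$ into paths by Lovász's theorem. On each long path, mark consecutive disjoint groups of $k$ internal vertices. A vertex lies in at most $k$ groups, so the groups have distinct representatives. Splitting at these gives paths of length at most $3k$. At each $v\in I$, pair its edges to $V(H)\setminus I$ into paths of length two. Treat the remaining edges as paths of length one. Now each vertex is an end of $\tilde O(1)$ paths.

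Color each path alternately red and blue, with an independent random start. We describe the red half; the blue half is treated identically. For $u\notin I_i$, let $\nu(u)$ be its red degree minus its blue degree in $F-I_i$. A path with $u$ as an internal vertex avoids $I_i$. Hence $\nu(u)=\tilde O(1)$, and $\nu(u)$ has mean zero and depends only on the paths ending at $u$.

Double $w_i$ on the red edges and discard the blue edges. The total at $u$ changes by $2^j\nu(u)/k$, plus a mean-zero sum of $O(k)$ independent terms of size $\tilde O(k^{-2})$. To cancel the first term, subtract $2^{2j+1}\nu(u)/k^2$ from each red edge of $F-I_i$ at $u$ whose path does not end at $u$. This cancels it up to $\tilde O(k^{-2})$.

The corrections made by neighbors change the total at a vertex $z$ by
$$-\frac{2^{2j+1}}{k^2}\sum_u 1[uz\text{ is red}]\,\nu(u),$$
summed over the edges $uz$ of $F-I_i$ whose path does not end at $u$. Each summand is a product of independent factors and has mean zero. The sum depends on $\tilde O(k)$ paths, each with effect $\tilde O(1)$. By a local choice, every deficiency therefore changes by at most $k^{-1.45}$.

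In the same choice, we keep all neighborhood sums of $1_{Z_i}$ and $k\hat y_i$ within $k^{0.55}$ of half their old values. Each codegree has mean at most a quarter of its old value, and we keep it within $k^{0.55}$ of its mean.

Put $m=k/s$ and $F_i=H_i-I_i$. At the end, $H_i$ has degrees $m+\tilde O(1)$, and
$$\frac{\operatorname{cod}_{H_i}}{m^2}\le\frac{\operatorname{cod}_H}{k^2}+k^{-1.4},\qquad \frac{\hat y_i(N_{H_i}(u))}{m}=Py_i(u)\pm k^{-1.4}.\tag{2}$$
Each vertex of $F_i$ has at least $0.9\gamma m$ neighbors in $Z_0$ and $0.9\gamma m/s^2$ in $Z_i$. The deficiency of $w_i$ is $\hat y_i\pm k^{-1.4}$.

Subtract $k^{-1.3}/m$ from every weight, so that the deficiency is $\hat y_i+\varphi$ with $0\le\varphi\le2k^{-1.3}$. Relocate $\varphi$ to $Z_i\setminus I_i$. The weights are now $1/m+\tilde O(k^{-2})$, and the deficiency lies between $\hat y_i$ and $\hat y_i+k^{-1.2}1_{Z_i}$.

**Step 3: odd sets.** Suppose $S\subseteq V(F_i)$ has $|S|\ge3$ and weight less than 1 leaving it. Then fewer than $2m$ edges of $F_i$ leave $S$, which forces $|S|\ge m/2$. Summing the second estimate in (2) over $S$ gives
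$$\hat y_i(S)\ge(1-k^{-0.3})(Py_i)(S)-\tilde O(1/k).$$
This exceeds 1 if $|S|\ge2sk$. Otherwise apply Lemma 3 to $H_i\subseteq H$, with $N=2s$ and $\tau=k^{-0.4}$. It gives a set $S'\subseteq S$ that is $k^{0.9}$-closed in $H$. Then
$$(Py_i)(S)\ge(1-2k^{-0.1})y_i(S')\ge1+1/(2s),$$
so again $\hat y_i(S)\ge1$. By Edmonds' theorem, $w_i$ lies in the matching polytope.

**Step 4: rounding.** Add the sets $N_H(u)\cap(Z\setminus Z_0)$ to the star sets. Each star statistic of the $w_i$ is $s|T|/k\pm2$, and each pair statistic is $o(1)$. Apply Lemma 4(b) to obtain matchings $M_i$. Let $D_i$ be the set of uncovered vertices of $F_i$ outside $Z_i$. These are defects, and it remains to repair them.

**Step 5: repair.** Select each edge of $M_i$ with probability $s^{-1/2}$. Put a random end in $U_i^+$ and the other in $U_i^-$. Add $D_i$ to $U_i^-$. Each neighborhood has only $\tilde O(1)$ vertices uncovered by $M_i$. By a local choice we may therefore assume:

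* each vertex belongs to $U_i^+\cup U_i^-$ for at most $s^{0.6}$ indices $i$;
* each vertex of $F_i$ has $(1\pm k^{-0.3})m/(2\sqrt s)$ neighbors in each of $U_i^+$ and $U_i^-$;
* among its neighbors in $U_i^-$, the proportions in $Z_0$ and $Z_i$ are at least $0.8\gamma$ and $0.8\gamma/s^2$.

All further changes to $M_i$ take place in the bipartite graph $B_i=F_i[U_i^-,U_i^+]$. They therefore change star and pair statistics by $O(s^{0.6})$.

Put $t_0=\lceil\lambda^2/\gamma\rceil=o(s^{0.1})$. Initially all vertices of $Z_0$ are *unused*. Suppose some $B_i$ has an alternating path of even length at most $2t_0$, possibly zero, from $D_i$ to an unused $z\in Z_0$. Switch along it, remove its first vertex from $D_i$, remove $z$ from $U_i^-$, and declare $z$ used. Repeat while possible. By Lemma 4(b), a set of diameter at most 10 contains at most 8 used vertices.

We repair the remaining defects fractionally first. Fix $i$ and put $\pi_0=1_{D_i}$. For each edge $zz'\in M_i$ with $z\in U_i^+$, define
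$$q_{t+1}(z')=\sum_{u\in N_{B_i}(z)}\frac{\pi_t(u)}{d_{B_i}(u)}.$$
Let $q_{t+1}=0$ elsewhere, and put $\pi_{t+1}=q_{t+1}(1-1_{Z_i})$. Then $\|q_1\|_\infty=\tilde O(1/k)$, and for $t\ge1$,
$$\|q_{t+1}\|_\infty\le\left(1-\frac{\gamma}{2s^2}\right)\|q_t\|_\infty .$$
For $t\le t_0$, the function $\pi_t$ vanishes on unused vertices of $Z_0$, so this factor improves to $1-\gamma/2$. Hence $\sum_tq_t<1$ and $\sum_{t>t_0}q_t\le e^{-\lambda^2/2}$ everywhere.

Give each edge $uz$ of $B_i$, with $u\in U_i^-$, weight $\sum_t\pi_t(u)/d_{B_i}(u)$. Give each matching edge $zz'$ the additional weight $1-\sum_tq_t(z')$. The deficiency is $\sum_tq_t$ on $Z_i\cap U_i^-$ and zero elsewhere. As $B_i$ is bipartite, this weighting lies in its matching polytope.

The recursion is linear, and each vertex of $D_i$ contributes total deficiency at most 1. Over all $i$, at most 8 defects can reach a given member of the local family within $t_0$ steps. Its total deficiency is thus at most 9. Apply Lemma 4(a) and use the resulting matchings inside the $B_i$. This adds at most $(\lambda+3)^2$ holes to each member of the local family, and the new holes of $M_i$ lie in $Z_i$.

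Now $J_i$ consists of vertices of $Z_i$ and vertices of $Z_0$ used for index $i$. This proves property 1. Summing the errors above gives properties 2 and 3. For the bound on $|N_M(u)\cap J|$, use the star set $N_H(u)\cap(Z\setminus Z_0)$, which has size $O(k/s)$. ∎

A *state* is a tuple $(H,k,Z,A)$ with $d_H=k-1_Z-1_A$. Here $k$ colors remain, the vertices of $Z$ have a spare hole, and those of $A$ have a reserved hole.

**Lemma 7.** *Consider a state with $P1_Z=\zeta\pm\theta$ and $P1_A=\rho\pm\theta$, where $2\gamma\le\zeta\le1$, $0\le\rho\le1$ and $\eta^{1/2}\le\theta\le\eta^{1/5}$. Let $I_1,\dots,I_s\subseteq A$ be as in Proposition 6, with union $I$. Let $g_i$ be edge weightings with $|g_i|\le10/k^2$, and put $b_i=P1_{I_i}+\partial g_i$. Suppose that $b_i\ge\gamma^3/k$ and that, in $H$,*

*$(\ast)$ every $k^{0.9}$-closed set disjoint from $I_i$ has an $\eta^{1/2}k$-closed subset $S_0$ with $b_i(S_0)\ge1+\gamma^2$.*

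*Then Proposition 6 applies with*
$$y_i=\frac{1_{Z\setminus I_i}}{\zeta}\Big((1+O(\theta/\zeta))P^2b_i+O(\theta/k)\Big).\tag{3}$$
*It gives a state $(H-M,k-s,Z\setminus J,A\setminus I)$, with operator $P'$, satisfying the following.*

*(a) For $\Delta^{O(1)}$ prescribed sets $W$, we have $P'1_W=P1_W+O(s^{2/3}/k)$. Also $P'1_{Z\setminus J}=P1_Z-P1_J+O(s^{2/3}/k)$.*

*(b) $\operatorname{cod}_{H-M}\le(1-2s/k)\operatorname{cod}_H+3s^{2/3}$.*

*(c) Suppose $\sum_ib_i=B+O(\theta s/k)$ for a constant $0\le B\le4\zeta s/k$. Then*
$$P'1_{Z\setminus J}=\zeta-B\pm\theta(1+O(s/k)).$$
*The same estimate holds for the density of $Z\setminus J$ in each member of the local family that has size at least $k$ and $Z$-density $\zeta\pm\theta$.*

*Proof.* Give each edge $e$ of $H-I_i$ weight $1/(k-\zeta-\rho)-g_i(e)$. The deficiency is
$$\varphi=b_i+(1_Z+1_A-\zeta-\rho)/k+\tilde O(k^{-2}).$$
Relocate it to $Z\setminus I_i$. In (1) we have
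$$\omega=Pb_i\pm3\theta/k=(1+O(\theta/\gamma^3))Pb_i>0 .$$
This gives (3), the required bounds on the weights, and $Py_i\ge1/(sk)$. For $S_0$ as in $(\ast)$, closedness gives
$$y_i(S_0)\ge(1-O(\eta^{1/2}/\gamma))\,\omega(S_0)\ge(1-O(\theta/\gamma^3))\,b_i(S_0)\ge1+1/s.$$
So Proposition 6 applies.

Its property 2, with star sets $N_H(u)\cap W$, $N_H(u)\cap Z$ and $N_H(u)\cap N_H(v)$, gives (a) and (b). For (c), let $T$ be a neighborhood or one of the stated sets. By (3), $\sum_iy_i(T)=|T|(B+O(\theta s/k))$. Property 3 gives the same estimate for $|J\cap T|$, because $\theta\sqrt s\gg\lambda$. Now use (a). ∎

Over any sequence of batches, the errors $O(s^{2/3}/k)$ sum to $O(\lambda s^{-1/3})=o(\eta)$.

## 5. Finishing the edge-coloring

**Proposition 8.** *Let $k_0=(1+o(1))\gamma\Delta$. Suppose $H$ has degrees $k_0-1_Z$ and codegrees at most $2\gamma k_0$, and that $P1_Z=\zeta_0\pm\eta^{1/4}$ with $\zeta_0\ge\delta/2$. Then $H$ is $k_0$-edge-colorable.*

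*Proof.* Put $D=\lceil\Delta^{1/4}\rceil$, $h=\lfloor\log_2(k_0/\Delta^{1/50})\rfloor$ and $\zeta_1=\zeta_0/(h+2)\ge\gamma\lambda/3$. Randomly partition $Z$ into $Z^*,Z^0,\dots,Z^h$, and take a random bipartition of $V(H)$. By a local choice, every neighborhood meets each part, each side, and their intersections in the expected number of vertices, up to $k_0^{0.51}$.

**A bipartite reserve.** Let $F$ be the graph of crossing edges, and give its edges weight $1/\Delta(F)$. The deficiencies are nonnegative and $O(k_0^{-0.4})$. Relocate them to $Z^0$. The weights are now $(2+o(1))/k_0$, and the deficiency is supported on $Z^0$ with values in $[0,1/D]$.

Multiply the weights by $D$. We round them to 0 or 1 so that every degree, and every degree into $Z^*$, is rounded up or down. This is a flow problem, because the constraints on each side form a laminar family. We obtain a bipartite graph $R$ with degree $D$ outside $Z^0$ and degree $D-1$ or $D$ on $Z^0$. Every vertex has at least $\gamma D$ neighbors in $Z^*$ in $R$. Set $R$ aside and put $k=k_0-D$.

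**Reducing the degree.** To *pad* a set means to take two copies of the entire configuration and join each vertex of the set to its twin by a new uncolored edge. It suffices to color the padded graph. Padding raises the degrees in that set by one and creates only new codegrees at most 2. First pad the vertices of $Z^0$ that have degree $k-1$.

In phase $j=1,\dots,h$, apply Lemma 7 repeatedly until $k\le k_0/2^j$. Use $Z^j$ as the initial spare set, and take
$$A=Z^*\cup Z^{j+1}\cup\dots\cup Z^h,\qquad I_i=\varnothing,\qquad g_i=20\gamma/k^2 .$$
At the end of the phase, pad what remains of the spare set.

We check the hypotheses. By (b), the bound $\operatorname{cod}\le3\gamma k$ persists. For a $k^{0.9}$-closed set $S$,
$$(1-o(1))|S|\le\sum_u(P1_S(u))^2\le|S|/k+3\gamma|S|^2/k.$$
Thus $|S|\ge k/(4\gamma)$, and $(\ast)$ holds with $S_0=S$. By (a), untouched parts of $Z$ and their unions keep their neighborhood densities to within $2\eta^{1/4}$. So each phase starts with $\zeta=\zeta_1$ and $\theta=2\eta^{1/4}$. By (c), with $B=20\gamma s/k$, the phase decreases $\zeta$ by at most $20\gamma$ and multiplies $\theta$ by $O(1)$.

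We are left with $R$ and a graph $L$ with degrees $\ell-1_{Z^*}$, where $\ell\le2\Delta^{1/50}$. There are $\ell+D$ unused colors.

**Absorbing $L$.** Let $t$ be the least power of two exceeding $\ell$. Color $L$ with $t$ colors by Vizing's theorem. At each vertex call $t-\ell$ hole tokens *mandatory*. Each vertex of $Z^*$ has one further, *optional* token. By Lemma 5, we may assume that each $R$-neighborhood contains, in each color, $p\pm4\lambda\sqrt D$ mandatory tokens and at least $D^{0.9}$ optional ones, where $p=(t-\ell)D/t$.

Process the colors in turn. For color $\beta$, consider the uncolored edges of $R$ between vertices missing $\beta$. This graph has minimum degree at least $p-4\lambda\sqrt D+D^{0.9}-t$. Each vertex has at most $p+4\lambda\sqrt D$ neighbors whose $\beta$-token is mandatory. By Hall's theorem, the mandatory vertices on either side can be covered by a matching. The union of these two matchings contains a matching covering both sets (the Mendelsohn–Dulmage theorem). Color it $\beta$.

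The uncolored part of $R$ now has maximum degree at most $D-(t-\ell)$. König's theorem colors it with the remaining colors. ∎

## 6. Blocks and the auxiliary graph

A *core* is a pair $(X_0,Y_0)$ of nonempty sets of size at most $\Delta$, equal or disjoint, such that each vertex of either has at least $(1-\varepsilon)\Delta$ neighbors in the other. Fix a maximal family of vertex-disjoint cores in $G$.

Extend $X_0$ to $X$ by adding each vertex outside the chosen cores that has at least $(1-\mu)\Delta$ neighbors in $Y_0$. Define $Y$ symmetrically. The resulting disjoint *blocks* $(X,Y)$ have *sides* $X$ and $Y$. A block is a *clique block* if $X=Y$, and a *bipartite block* otherwise. Its $X$–$Y$ edges are *internal*, and all other edges meeting it are *external*. Vertices in no block are *ordinary*. For each side $X$:

* $(1-\varepsilon)\Delta\le|X_0|\le\Delta$ and $|X\setminus X_0|\le2\varepsilon\Delta$.
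* Core vertices have at most $\varepsilon\Delta$ external edges, and other vertices of $X$ at most $\mu\Delta$. These numbers sum over $X$ to at most $2\varepsilon\Delta^2$.
* Each ordinary vertex has fewer than $(1-\mu)\Delta$ neighbors in $X_0$.

An ordinary vertex is *big for $X$* if it has at least $\mu^2\Delta$ neighbors in $X$. Let $\Gamma$ consist of the edges of $G$ between ordinary vertices, together with all pairs that are big for a common side. At most $2\varepsilon\Delta/\mu^2$ vertices are big for a given side, and a vertex is big for at most $\mu^{-2}$ sides. So a big vertex has $\Gamma$-degree at most $(1-\mu^2+2\varepsilon/\mu^4)\Delta<(1-\varepsilon)\Delta$. In particular $\Delta(\Gamma)\le\Delta$.

**Lemma 9.** *If $|T|,|T'|\le\Delta$, then at most $(1-\varepsilon^2/16)\Delta^2$ pairs in $T\times T'$ are adjacent in $\Gamma$.*

*Proof.* Suppose not. In each of $T,T'$, keep only the vertices with at least $(1-\varepsilon/4)\Delta$ neighbors in the other. Each set loses fewer than $\varepsilon\Delta/4$ vertices. Each remaining vertex has at least $(1-\varepsilon/2)\Delta$ neighbors in the other remaining set, and so is ordinary and not big. If the remaining sets are disjoint, they form a core. Otherwise their intersection, paired with itself, is a core. Both contradict maximality. ∎

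**The graph $G^*$.** Take two copies of $G$, with their blocks and with two copies of $\Gamma$. Lemma 9 still holds, since cores are connected. In each clique block, replace the two copies $uv,u'v'$ of every internal edge by $uv',u'v$. Its two copies now form one bipartite block.

Put $r=\lceil3\varepsilon\Delta\rceil$ and $a=\lfloor(1-\mu/10)\Delta\rfloor$. In each block, the core graph between $X_0$ and $Y_0$ has at least $(1-2\varepsilon)\Delta^2$ edges. It has a $\Delta$-edge-coloring whose class sizes differ by at most one. Hence it has disjoint matchings $N_1,\dots,N_a$, of size $\Delta-a$ for $i\le r$ and $\Delta-r$ for $i>r$.

Add new vertices $x_i,y_i$ for $i\le a$. Replace each $xy\in N_i$, where $x\in X_0$, by $xy_i$ and $x_iy$. Join $x_i$ to $y_j$ whenever $\min(i,j)\le r$. The resulting graph $G^*$ is simple and $\Delta$-regular, and external edges are unchanged. The *enlarged block* has sides $X^*=X\cup\{x_i\}_{i\le a}$ and $Y^*=Y\cup\{y_i\}_{i\le a}$.

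Each $x_i$ with $i>r$ misses at most $r$ vertices of $Y_0$. So all but $3r$ vertices of $Y_0$ have at least $\Delta/2$ new neighbors, and likewise for $X_0$. It follows that every block vertex is within distance two of a new vertex, and the enlarged block has diameter at most 7.

In each enlarged block, form $\min(|X^*|,|Y^*|)$ disjoint pairs, each with one vertex from each side. These pairs, and all remaining single vertices of $G^*$, are the *units*.

**Lemma 10.** *There are disjoint $\eta\Delta$-closed sets in $G^*$, called pieces, each of size at most $4\Delta/\gamma$, with the following properties.*

*(a) Every $\eta^3\Delta$-closed set of size at most $4\Delta/\gamma$ contains all but $\eta\Delta$ vertices of some piece.*

*(b) A piece meeting an enlarged block contains all but $8\eta\Delta$ of its vertices.*

*Proof.* Call $Q$ admissible if $|Q|\le4\Delta/\gamma$ and $Q$ is $t(Q)$-closed, where $t(Q)=\eta\Delta-\eta\gamma|Q|/8$. Let the pieces be a maximal disjoint family of inclusion-minimal admissible sets.

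A set $S$ as in (a) is admissible, so it meets a piece $Q$. The set $Q\cap S$ is $(t(Q)+\eta^3\Delta)$-closed. If $|Q\setminus S|>\eta\Delta$, it is admissible, contradicting minimality.

For (b), the piece contains at least $(1-2\mu)\Delta$ vertices of one enlarged side. By the count of new neighbors above, it contains a new vertex. As $r>\eta\Delta$, closedness along the edges $x_iy_j$ shows that it contains all but $2\eta\Delta$ new vertices. It therefore contains all but $O(\varepsilon\Delta)$ vertices of the enlarged block. Each omitted vertex then has at least $\Delta/2$ neighbors in the included part, which sends at most $4\eta\Delta^2$ edges out of the piece. ∎

## 7. Coloring the auxiliary graph

Put $K=\lambda^5$.

**Proposition 11.** *There are a proper $(\Delta+2)$-edge-coloring of $G^*$ and a map $c:V(G^*)\to[\Delta+2]$ such that:*

*(i) $c(v)$ is missing at $v$, and $c$ is constant on units and proper on $\Gamma$;*

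*(ii) for each side $X$ and color $\beta$, the ordinary vertices of color $\beta$ that are not big for $X$ send at most $\lambda^3\mu^2\Delta$ edges to $X$;*

*(iii) each color is missing at no more than $K$ vertices of each enlarged side.*

*Proof.* Start from the state $H=G^*$, $k=\Delta+2$, $Z=A=V(G^*)$. In each application of Lemma 7, give $I_i$ and $M_i$ a common new color. Thus $A$ is the set of uncolored vertices. The local family consists of the neighborhoods and the enlarged sides.

### 7.1 Invariants

After $t$ colors, put $\rho=1-(1+\gamma)t/\Delta$. The main stage runs while $\rho\ge\eta^{1/2}$, so $k\ge\gamma\Delta/2$ throughout. Let $\mathcal T$ consist of:

* the sets $N_\Gamma(u)$, and $N_\Gamma(u)\setminus N_\Gamma(v)$ for $v\in N_\Gamma(u)$;
* the sets $T_u=\{v\in N_\Gamma(u):|N_\Gamma(u)\setminus N_\Gamma(v)|\ge\varepsilon^2\Delta/60\}$;
* the set of ordinary neighbors of each block vertex;
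* the enlarged sides.

We maintain
$$P1_A=\rho\pm\eta,\qquad |A\cap T|=\rho|T|\pm\eta\Delta\quad(T\in\mathcal T),\tag{4}$$
$$\operatorname{cod}_H/k^2\le\operatorname{cod}_{G^*}/\Delta^2+s^{-1/4}/k.\tag{5}$$
We also maintain that $P1_Z$, and the density of $Z$ in each enlarged side, equal $\zeta\pm\theta$. Initially $\zeta=1$ and $\theta=\eta^{1/2}$.

### 7.2 A random color class

Put $p=(1+\gamma)/(\rho\Delta)$ and $d=\lceil(\rho+\eta)\Delta\rceil$, so that $1\le p(d+1)\le1+2\gamma$. Give each ordinary vertex of $\Gamma[A]$ private dummy neighbors to raise its degree to $d$. Assign independent uniform priorities to all these vertices. Let $L^1$ be the set of ordinary vertices that precede all their neighbors. Let $L^2$ be an independent copy of $L^1$.

If an enlarged block has $N$ uncolored units, then $1.9<pN<2$ by (4). Choose two of them uniformly with probability $pN-1$, and one otherwise. Let $L^0$ be the union of these independent choices over all blocks.

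Put $\hat I=L^0\cup L^1\cup L^2$. Any $j$ given vertices lie in $L^1$ with probability at most $j!/(d+1)^j$, since they must all precede the $d$ neighbors of the last of them. Hence any $j$ distinct units lie in $\hat I$ with probability at most $(2jp)^j$.

Suppose $0\le w\le W$ and $p\,w(A)\le W$. Expanding the $j$th power gives $\mathbb E\,w(\hat I)^j\le(4jW)^j$: each successive factor contributes at most $2jW$ from repeated units and $2jW$ from new ones. Taking $j=\lceil\lambda^2\rceil$ gives
$$\Pr\big(w(\hat I)>\lambda^3W\big)\le e^{-\lambda^2}.\tag{6}$$

Two distinct vertices of $A$ that are nonadjacent in $\Gamma$ both lie in $L^0\cup L^1$ with probability at least $p^2/4$. For two ordinary vertices, it suffices that they come first in the union of their closed neighborhoods. The other cases follow from the definition of $L^0$. By (6), the number of selected pairs between two neighborhoods exceeds $4\lambda^6$ only with negligible probability. Comparing with its expectation gives:

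**(†)** Let $T,T'\subseteq A$ have size at most $2/p$. Suppose $T\times T'$ contains at least $\varepsilon^4(\rho\Delta)^2/10^4$ pairs of distinct $\Gamma$-nonadjacent vertices. Then $L^0\cup L^1$ contains such a pair with probability at least $\varepsilon^5$.

For an ordinary $u\in A$, let $\xi=|N_\Gamma[u]\cap L^1|$. Then $\mathbb E\xi\le1$ and
$$\Pr(\xi=0)\ge1-\mathbb E\xi+\Pr(\xi\ge2).$$
If $d_\Gamma(u)\le(1-\varepsilon^2/100)\Delta$, then $1-\mathbb E\xi\ge\varepsilon^2/200$. Otherwise Lemma 9 gives $|T_u|\ge\varepsilon^2\Delta/60$, so (4) and (†) give $\Pr(\xi\ge2)\ge\varepsilon^5$. In both cases $\Pr(\xi=0)\ge2\gamma$.

Start with $L^0\cup L^1$, and add each $u\in L^2\setminus N_\Gamma[L^1]$ independently with a probability chosen to make its overall inclusion probability exactly $p$. The preceding bound makes this possible. The result is a $\Gamma$-independent union of units that contains each vertex of $A$ with probability $p$.

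### 7.3 Choosing a batch

Put $n_0=\lceil\varepsilon^6s\rceil$. Call the first $\lceil2\delta\Delta/n_0\rceil$ batches *early*. They use at most $2\varepsilon^4\Delta+s$ colors.

Take $s$ independent random classes, and keep each unit only in the first class containing it. This gives $I_1,\dots,I_s$. For a fixed set $T$ of size $\tilde O(\Delta)$, at most $\lambda$ classes lose a vertex of $T$, except with probability $e^{-\Omega(\lambda^2)}$. Indeed, (6) bounds the earlier selections in $T$ by $\tilde O(1)$, and the next class then repeats one with probability $\tilde O(1/\Delta)$.

A local choice gives the following properties.

* **(R1)** $|I\cap T|=sp|A\cap T|\pm s^{2/3}$ for $T\in\mathcal T$ and for each $H$-neighborhood $T$.
* **(R2)** Each $I_i$ satisfies (ii), and has at most $\lambda^4$ vertices in each $H$-neighborhood and each enlarged side. Also $\sum_{v\in I_i\setminus\{u\}}\operatorname{cod}_H(u,v)/k^2\le\lambda^4/\Delta$ for every $u$.
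* **(R3)** Each piece is missed by only $O(\eta^{1/2}s)$ of the $I_i$.
* **(R4)** In an early batch, for each edge $ww'$ of $H$, at least $n_0$ of the $I_i$ contain distinct vertices $v\in N_H(w)$ and $v'\in N_H(w')$.

For (R1), apply Hoeffding's inequality to the $s$ classes, truncated using (6). Property (R2) follows from (4)–(6). For (ii), use the weights $d_{G^*}(v,X)$ on ordinary vertices not big for $X$, with $W=\mu^2\Delta$. For the codegree sum, use $W=2/\Delta$.

For (R3), it suffices that one random class misses a piece $Q$ with probability $O(\eta/\rho)$. If $Q$ meets an enlarged block, this follows from Lemma 10(b). Otherwise its vertices are ordinary and not big. By (4), $|Q\cap A|\ge\rho\Delta/2$, and each vertex of $Q\cap A$ has $O(\eta\Delta)$ neighbors outside $Q$, including dummies. So the first vertex of $Q\cap A$ lies in $L^1$ with probability $1-O(\eta/\rho)$.

For (R4), note that $|N_H(w)\cap A|\ge(1-5\varepsilon^4)\Delta$ in early batches. By Lemma 9 and (†), each class contains a suitable pair with probability at least $\varepsilon^5$.

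### 7.4 Removing the matchings

In an early batch, *mark* each edge for exactly $n_0$ of the indices given by (R4). In other batches, mark nothing. Put
$$g_i(e)=\frac{\gamma}{k\Delta}+\frac{2}{k\Delta}\,1[e\text{ lies in a piece missed by }I_i]-\frac{1}{2k^2}\,1[e\text{ is marked for }i].\tag{7}$$
Both ends of an edge marked for $i$ have a neighbor in $I_i$. Hence $b_i\ge\gamma/(2\Delta)\ge\gamma^3/k$.

We verify $(\ast)$. Let $S$ be $k^{0.9}$-closed in $H$ and disjoint from $I_i$. If $|S|\ge4\Delta/\gamma$, take $S_0=S$. Otherwise use (5) to apply Lemma 3 to $H\subseteq G^*$, with $N=4/\gamma$ and $\tau=s^{-1/5}$. This gives a subset $S'\subseteq S$ that is $\eta^3\Delta$-closed in $G^*$. By Lemma 10, some piece $Q$ has $|Q\setminus S'|\le\eta\Delta$. Put $S_0=Q\cap S'$. It is $2\eta\Delta$-closed in $G^*$, so it is $\eta^{1/2}k$-closed in $H$ and has at least $(1-2\eta)\Delta$ vertices.

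If $I_i$ misses $Q$, the second term of (7) gives $b_i(S_0)\ge2-o(1)$.

Otherwise take $v\in I_i\cap Q$. It contributes $1-O(\eta/\gamma)$ to $(P1_{I_i})(S_0)$. Let $U$ be the set of vertices in $S_0$ with an $H$-neighbor in $I_i\setminus\{v\}$. These contribute at least $|U|/k$ more. Every marked edge inside $S_0$ has an end in $U$, so such edges subtract at most $|U|/k$. Marked edges leaving $S_0$ subtract $O(\eta/\gamma^3)$. The first term of (7) adds at least $\gamma/2$. Hence $b_i(S_0)\ge1+\gamma^2$.

Apply Lemma 7. Invariant (4) persists by (R1) and part (a), since the total error over all batches is $o(\eta)$ after normalization. Invariant (5) persists by part (b), since $\operatorname{cod}_H/k^2$ increases by $O(s^{2/3}/k^2)$ per batch. By (R1) and (R3), part (c) applies with
$$B=\frac{(1+2\gamma)s}{\Delta}-\frac{n_0}{2k}\,1[\text{the batch is early}].$$
During the early batches $\zeta=1-o(1)$. Afterwards,
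$$\zeta=\rho-\gamma t/\Delta+(1+o(1))\delta=\rho+(1+o(1))\delta .$$
Thus $\zeta\ge\max(2\gamma,k/(2\Delta))$ and $B\le4\zeta s/k$, as required. Finally,
$$\theta\le\eta^{1/2}\prod(1+O(s/k))\le\eta^{1/2}\gamma^{-O(1)}.$$
Fix $C_1$ large enough that this is at most $\eta^{1/3}$.

By (R2) and (3), we also have
$$y_i\le O\big(\lambda^4/(\zeta\Delta)\big)\,1_Z .\tag{8}$$
So $y_i$ sums to $O(\lambda^4)$ on each enlarged side. Proposition 6(3) and (R2) now give (iii) for these colors.

### 7.5 The remaining vertices and edges

At the end of the main stage, $\rho=(1+o(1))\eta^{1/2}$. Assign each uncolored unit independently and uniformly to one of $s\lceil\rho\Delta/s\rceil$ cells. The bound (6) applies to each cell. By a local choice, every cell satisfies (R2) with $3\lambda^3$ in place of $\lambda^4$, and has at most $2\lambda^3$ vertices in each $\Gamma$-neighborhood. Split each cell greedily into $\lceil3\lambda^3\rceil$ possibly empty $\Gamma$-independent unions of units.

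Process these $O(\lambda^3\eta^{1/2}\Delta)$ classes in batches. Use (7) with no marks, and apply Lemma 7 with $\zeta$ fixed, $\rho=0$ and $\theta=\eta^{1/4}$. Conditions (5), (R2), $(\ast)$ and (8) hold as before. By (8), the densities of $Z$ change in total by $O(\lambda^7\eta^{1/2})=o(\eta^{1/4})$, and $P1_A=O(\eta^{1/2})$. So the hypotheses persist, and (iii) holds for these colors too.

Now $A=\varnothing$, $k=(1+o(1))\gamma\Delta$ and $\zeta=(1+o(1))\delta$. By (5), all codegrees are at most $2\gamma k$. Proposition 8 colors $H$ with the remaining $k$ colors, none of which is a vertex color.

An enlarged side has $O(\delta\Delta)$ holes in these colors. Let $t$ be the largest power of two not exceeding $k$. Apply Lemma 5 to the first $t$ of these colors and then to the last $t$. Each color then has $O(\delta/\gamma+\lambda^2)\le K$ holes on each enlarged side. ∎

## 8. Restoring the blocks

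In the first copy of $G$, keep the colors that Proposition 11 gives to the ordinary vertices and the non-internal edges. It remains to color the block vertices and the internal edges.

Fix a side $X$ and a color $\beta$. At least $a-r-K$ of the vertices $y_i$ with $i>r$ have a $\beta$-edge, and at most $r$ of these edges end outside $X$. Hence
$$\text{at most }|X|-a+2r+K\le\mu\Delta/9\text{ vertices of }X\text{ have an external }\beta\text{-edge}.\tag{9}$$
Let $m_\beta(X)$ count the vertices of $X$ with no external $\beta$-edge.

### 8.1 Choosing the colors of the holes

For each side $X$ we choose $2|X|$ colored tokens, to become its holes. Of these, $|X|$ are *primary* and will be the vertex colors. The others are *secondary*. Each color will occur on at most $10K$ tokens of a side.

**Clique blocks.** Call $\beta$ *odd* if $m_\beta(X)$ is odd. The number $q$ of odd colors is even, because $\sum_\beta m_\beta(X)=2e(G[X])+2|X|$.

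If $|X|\le\Delta+1$, choose $|X|$ distinct primary colors, including as many odd colors as possible.

If $|X|=\Delta+1+j$ with $j\ge1$, the complement of $G[X]$ has minimum degree at least $j$. Since $2j\le|X|$, it has a matching of size $j$. Glue each matched pair of vertices. Choose $\Delta+1$ primary colors, to be assigned bijectively to the glued pairs and the remaining vertices. A color assigned to a pair supplies a token to both of its vertices.

After the primary colors are assigned, consider the colors whose number of primary tokens differs in parity from $m_\beta(X)$. Their number is congruent to $|X|$ modulo 2. It is also at most $|X|$: it equals $|q-|X||$ in the first case and is at most $\Delta+2$ in the second. Give each such color one secondary token, and distribute the other secondary tokens evenly in equal-colored pairs. The number of $\beta$-tokens is then congruent to $m_\beta(X)$ modulo 2.

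**Bipartite blocks.** Put $e_\beta=m_\beta(X)-m_\beta(Y)$. Let $E^+$ and $E^-$ be the sums of the positive parts $e_\beta^+$ and the negative parts $e_\beta^-$.

Every non-external edge of the enlarged block joins its two sides. Hence $e_\beta$ equals the number of $\beta$-holes in $X^*$ minus the number in $Y^*$. So $|e_\beta|\le K$ and $E^+-E^-=2|X|-2|Y|$.

There are at least $2a$ paired units, each having a common hole color on both sides. Therefore $E^+\le2|X^*|-2a=2|X|$, and
$$t=2|X|-E^+=2|Y|-E^-\ge0.$$

Partition the colors into $C_X$ and $C_Y$. Put those with $e_\beta>0$ in $C_X$ and those with $e_\beta<0$ in $C_Y$, and divide the rest evenly. Both parts have size at least $\Delta/(4K)$. Indeed, either at least $\Delta/2$ colors have $e_\beta\ge0$, or $E^+\ge E^--6\varepsilon\Delta\ge\Delta/3$. The argument for $C_Y$ is symmetric.

Give $X$ exactly $e_\beta^+$ tokens of color $\beta$, and give $Y$ exactly $e_\beta^-$. Then add the same $t$ tokens to both sides: $\lfloor t/2\rfloor$ spread evenly over $C_X$, and $\lceil t/2\rceil$ spread evenly over $C_Y$. The side $X$ has $E^++\lfloor t/2\rfloor\ge|X|$ tokens with colors in $C_X$. Declare $|X|$ of them primary, and do likewise for $Y$ using $C_Y$. The numbers of $\beta$-tokens on the two sides differ by exactly $e_\beta$.

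### 8.2 Assigning the primary tokens

An *item* is a glued pair or an unglued block vertex. In this subsection, each primary color of a clique block counts as one token. Thus each side has equally many items and primary tokens.

A color is *blocked* at a vertex if it appears on an external edge there or on an ordinary neighbor. A block vertex has at most $2\mu\Delta$ blocked colors, and a core vertex has at most $2\varepsilon\Delta$. Call a token of $X$ *heavy* if its color is blocked at more than $\Delta/10$ vertices of $X$. There are at most $4\varepsilon\Delta^2$ blocked vertex–color pairs on $X$, so there are $O(K\varepsilon\Delta)$ heavy tokens.

An item is *plain* if it is a single core vertex. A token is *allowed* at an item of its side if its color is blocked at no vertex of the item and, when the token is heavy, the item is plain. Each item forbids $O(K\mu\Delta)$ tokens, and each plain item forbids $O(K\varepsilon\Delta)$. A token that is not heavy is allowed at $0.8\Delta$ or more items.

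At most one vertex big for $X$ has any given color, and it has fewer than $(1-\mu)\Delta$ neighbors in $X_0$. By (9) and Proposition 11(ii), the number of plain items allowing any given token is therefore at least
$$(\mu-\mu/9-\lambda^3\mu^2-O(\varepsilon))\Delta\ge\mu\Delta/2 .$$

So each side has an allowed bijection from items to tokens: place the heavy tokens greedily and apply Hall's theorem to the rest. Choose a uniformly random allowed bijection independently on each side.

A bad event says that items $u,u'$ joined by an external edge receive specified tokens $\sigma,\sigma'$ of the same color. Two events are neighbors if they share an item or a token. Put $w(\sigma)=1/\mu$ if $\sigma$ is heavy, and $w(\sigma)=1$ otherwise.

If $u$ holds $\sigma$, the bounds above give at least $\Delta/(4w(\sigma))$ items other than $u,u'$ with which $u$ can exchange tokens, keeping the bijection allowed. The exchange can be recovered from its result. Both new assignments involve $u$ or $\sigma$, so it creates no non-neighboring bad event. Apply this argument to $(u',\sigma')$, and then to $(u,\sigma)$ with $u'$ holding $\sigma'$. Conditional on avoiding any set of non-neighbors, the bad event has probability at most
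$$16\,w(\sigma)w(\sigma')/\Delta^2 .$$

For a fixed external edge, the sum of $w(\sigma)w(\sigma')$ over equal-colored pairs is $O(K\Delta+K^2\varepsilon\Delta/\mu^2)=O(K\Delta)$. So the probability bounds sum to $O(K\mu)=o(1)$ over the events containing a given item. They sum to $O(K\varepsilon/\mu^2)=o(1)$ over the events containing a given token. The lopsided local lemma avoids all bad events.

Color each block vertex with its primary color. This is proper across external edges by construction. It is proper across internal edges because distinct items of a clique block have distinct colors, and because $C_X\cap C_Y=\varnothing$ in a bipartite block.

### 8.3 Coloring the internal edges

On each side, assign one secondary token to each vertex, avoiding its vertex color and the colors of its external edges. Each vertex forbids $O(K\mu\Delta)$ tokens. By (9), each token is forbidden at $O(\mu\Delta)$ vertices. So Hall's theorem gives such an assignment.

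Let the palette of a block vertex consist of all colors except those of its two tokens and its external edges. Its size equals the internal degree of the vertex. By (9), each color is absent from $O(\mu\Delta)$ palettes in a block. By Section 8.1, each color lies in an even number of palettes in a clique block, and in equally many palettes on the two sides of a bipartite block. Each vertex is adjacent to all but $2\mu\Delta$ vertices of the opposite side.

Theorem 2 now colors the internal edges of every block from these palettes. The result is a total coloring of $G$ with $\Delta+2$ colors, which proves Theorem 1. ∎
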